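\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{The Cubulation Problem is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether a CAT(0) group acts freely on a CAT(0) cube complex.
Among the CAT(0) groups that do, no algorithm decides whether the complex can be taken finite dimensional, and the least dimension has no computable bound.
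Virtual cocompact cubulation is undecidable as well.
We also extend Wise's criterion from tubular groups to all finite graphs of finitely generated free abelian groups.
The extended criterion is decidable when the edge groups are cyclic, and undecidable as soon as edge groups of rank two are allowed.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{tube} is a cylinder attached to a space along both boundary circles, and a \emph{tubular group} is the fundamental group of finitely many tori joined by tubes along essential curves.
Wise showed that a tubular group acts freely on a CAT(0) cube complex exactly when certain equations between intersection numbers have a solution, called an \emph{equitable set}. He also settled the cocompact case \cite{Wise}.
Woodhouse proved that the complex dual to the resulting walls is finite dimensional exactly when no wall is \emph{dilated}, and that this can be tested \cite{W1}.
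He pointed out the lack of a simple criterion for a given group to have a finite dimensional cubulation, and later showed that for tubular groups this property is equivalent to virtual specialness \cite{W2}.
Further criteria for graphs of abelian groups appear in \cite{MM, WY}, and for graph manifolds in \cite{HP}.

This paper shows that for CAT(0) groups there can be no effective criterion for free, finite dimensional, or virtually cocompact cubulation.
A \emph{CAT(0) group} is a group acting properly and cocompactly by isometries on a CAT(0) space. Cube complexes may be infinite dimensional unless otherwise stated.
The following is a consequence of Theorem~\ref{thm:summary}.

\begin{thm}\label{mainA}
None of the following can be decided by an algorithm whose input is a finite presentation of a CAT(0) group $G$.
\begin{enumerate}
\item\label{A1} Whether $G$ acts freely on a CAT(0) cube complex.
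\item\label{A2} Whether $G$ acts freely on a finite dimensional CAT(0) cube complex, even if $G$ is known to act freely on some CAT(0) cube complex.
\item\label{A3} Whether a finite index subgroup of $G$ acts properly and cocompactly on a CAT(0) cube complex.
\end{enumerate}
\end{thm}

\noindent Each group used for (\ref{A1}) either acts freely on a locally finite, finite dimensional complex, or has an element of infinite order that fixes a point in every cubical action.
So (\ref{A1}) also holds for proper actions, for metrically proper actions, and for locally finite complexes.
The groups used for (\ref{A1}) and (\ref{A2}) are obtained by attaching at most two tubes to the product of a square complex and a circle.

Jankiewicz found small cancellation groups of arbitrarily large cubical dimension \cite{J}. For CAT(0) groups the dimension outgrows every computable function.

\begin{cor}\label{cor:dim}
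Consider the fundamental groups of compact nonpositively curved $3$-dimensional spaces that act freely on a finite dimensional CAT(0) cube complex.
The least dimension of such a complex is not bounded by any computable function of the length of a presentation.
\end{cor}

For arbitrary finitely presented groups, statements like Theorem~\ref{mainA} follow from the Adian--Rabin theorem.
That method relies on an unsolvable word problem, which CAT(0) groups do not have.
We rely instead on the following result.

\begin{thm}[Bridson--Wilton \cite{BW}]\label{thm:BW}
No algorithm decides whether the fundamental group of a given compact nonpositively curved square complex has a proper subgroup of finite index.
\end{thm}

\noindent The groups in Theorem~\ref{thm:BW} are all cocompactly cubulated. Our task is to make the existence of a cubulation depend on the existence of a finite quotient.

Our second theorem is independent of \cite{BW}. It keeps the vertex spaces as tori, and locates the point at which Wise's criterion stops being effective.

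\begin{defn}
A system of \emph{equitable norms} for a finite graph of finitely generated free abelian groups assigns to each vertex $v$ a finite family $\Xi_v$ spanning $\Hom(G_v,\Q)$. It is required that the norms
$\|a\|_v=\sum_{\xi\in\Xi_v}|\xi(a)|$
at the two ends of each edge agree on the edge group.
\end{defn}

\begin{thm}\label{mainB}
Let $G$ be the fundamental group of a finite graph of finitely generated free abelian groups.
\begin{enumerate}
\item\label{B1} $G$ acts freely on a CAT(0) cube complex if and only if there is a system of equitable norms.
\item\label{B2} This is decidable for graphs whose edge groups have rank at most one.
\item\label{B3} It is undecidable for graphs whose edge groups have rank at most two, even if there is only one vertex.
\end{enumerate}
\end{thm}

\noindent For tubular groups, (\ref{B1}) is Wise's theorem, and its proof follows his construction. The main point is (\ref{B3}), which is proven in Section~\ref{sec:compute}.
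We do not settle whether virtual specialness is decidable for CAT(0) groups, or whether the passage to a finite index subgroup can be removed from Theorem~\ref{mainA}(\ref{A3}).

\subsection{Walls and their Axes}

The material in this subsection is known in various forms; see \cite{Cornulier, Haglund, W3}.

Two subsets of a set are \emph{commensurate} if their symmetric difference is finite.
A \emph{commensurating action} of a group $G$ is a $G$-set $\Omega$ with a subset $M$ that is commensurate with all of its translates. Its \emph{length function}
\[
\ell(g)=\lim_{n\to\infty}\tfrac1n\,|M\mathbin{\triangle} g^nM|
\]
is invariant under conjugation.

An action on a CAT(0) cube complex gives a commensurating action, in which $\Omega$ is the set of halfspaces and $M$ is the set of halfspaces containing a base vertex $o$.
By Haglund's theorem \cite{Haglund}, $\ell(g)=0$ if and only if $g$ fixes a point.
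Conversely, given a commensurating action, the subsets commensurate with $M$ are the vertices of a CAT(0) cube complex, in which combinatorial distance is the size of the symmetric difference.
The group acts on this complex, and $g$ fixes no point if $\ell(g)>0$.

Let $V$ be a finitely generated abelian group with a commensurating action. An orbit $O$ is an \emph{axis} of $V$ if both $O\cap M$ and $O-M$ are infinite.

\begin{lem}\label{lem:axes}
There are finitely many axes. Each axis $O$ determines a nonzero homomorphism $\xi_O:V\to\Z$, whose kernel consists of the elements with finite orbits on $O$, and
\[
\ell(v)=\sum_O|\xi_O(v)|\qquad\text{for all }v\in V.
\]
If $S$ is the union of the axes, then $M-S$ is commensurate with a $V$-invariant subset of $\Omega-S$.
\end{lem}

\begin{proof}
Only finitely many orbits meet $M\mathbin{\triangle} sM$ for some $s$ in a fixed finite generating set. Every other orbit lies in $M$ or misses $M$.
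An orbit $O$ can be identified with a quotient group of $V$, and $O\cap M$ has finite boundary in the Cayley graph of this group.
An abelian group of rank other than one has at most one end.
So an axis has the form $\Z\times F$ with $F$ finite, and we can arrange that $O\cap M$ is commensurate with $\mathbb N\times F$.
Let $\xi_O(v)$ be $|F|$ times the $\Z$-coordinate of $v$. This axis contributes $|\xi_O(v)|$ to $|M\mathbin{\triangle} vM|$, up to a bounded error.
In any other orbit $M$ is finite or cofinite, so its contribution is bounded. The last statement follows by altering $M$ by a finite set in finitely many orbits.
\end{proof}

For an element $g$, let $W(g)$ be the union of the axes of $\la g\ra$.
It depends only on the commensurability class of $M$, so $hW(g)=W(hgh^{-1})$.
If $g\in V$, then the description above shows that
\begin{equation}\label{eq:W}
W(g)=\bigcup\,\{O : O\text{ is an axis of }V\text{ and }\xi_O(g)\neq0\}.
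\end{equation}
In particular $W(g^k)=W(g)$ for $k\neq0$.

Two halfspaces \emph{cross} if each of them and its complement meets the other and its complement. In a complex of dimension $d$, at most $d$ halfspaces pairwise cross.

\begin{lem}\label{lem:cross}
Let $g,h$ be commuting automorphisms of a CAT(0) cube complex. If $h$ fixes $\hh\in W(g)$ and $g$ fixes $\kk\in W(h)$, then $\hh$ and $\kk$ cross.
\end{lem}

\begin{proof}
The vertex $g^ph^qo$ lies in $\hh$ if and only if $g^{-p}\hh\in M$, and it lies in $\kk$ if and only if $h^{-q}\kk\in M$. Each condition both holds and fails as its exponent varies.
\end{proof}

\section{A Motivating Example}

\begin{exmp}\label{exmp}
Consider the tubular group
\[
\la x,u,s,t \mid [x,u]=1,\ s^{-1}x^2s=xu,\ t^{-1}u^2t=x^3u\ra .
\]
If $x$ and $u$ are orthogonal vectors of lengths $1$ and $\sqrt3$, then both ends of the first tube have length $2$ and both ends of the second have length $2\sqrt3$. So this is a CAT(0) group.

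A family of parallel walls in the torus is recorded by a homomorphism $\xi:\la x,u\ra\to\Z$, which we write as $(\xi(x),\xi(u))$. Call it \emph{diagonal} if both entries are nonzero.
Without diagonal walls we would have $\|x^pu^q\|=|p|\,\|x\|+|q|\,\|u\|$.
The first tube would then require $\|u\|=\|x\|$ and the second $\|u\|=3\|x\|$, so no norm would be equitable.
The first tube alone does allow such a norm. However, the element $xu$ then meets two transverse families of walls while its conjugate $x^2$ meets only one of them, and this forces infinite dimension.

Diagonal walls remove both obstructions. Let $\Xi$ consist of the following six homomorphisms and their negatives.
\[
\begin{array}{c|cccccc}
\xi & (2,0)&(1,3)&(1,-3)&(0,2)&(1,1)&(1,-1)\\ \hline
\xi(x^2) & 4&2&2&0&2&2\\
\xi(xu) & 2&4&-2&2&2&0\\
\xi(u^2) & 0&6&-6&4&2&-2\\
\xi(x^3u) & 6&6&0&2&4&2
\end{array}
\]
We will use two properties of $\Xi$.
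\begin{enumerate}
\item[(a)] The twelve values on $x^2$ are a permutation of the twelve values on $xu$. The same holds for $u^2$ and $x^3u$.
\item[(b)] Each of these four elements lies in the kernel of some member of $\Xi$.
\end{enumerate}
\end{exmp}

In Section~\ref{sec:negative} we enlarge $\la x\ra$ to a group $\Gamma$ that still commutes with $u$. It is chosen so that diagonal walls exist only if a prescribed group has a nontrivial finite quotient.

\section{Walls Extend Across Abelian Edge Groups}

The next proposition is Wise's construction of walls \cite{Wise}, stated for commensurating actions.

\begin{prop}\label{prop:glue}
Let $G$ be the fundamental group of a finite graph of groups with finitely generated abelian edge groups.
Suppose each vertex group $G_v$ has a commensurating action $(\Omega_v,M_v)$ whose length function is positive on nontrivial elements.
Suppose that for each edge $e$ with ends $v,w$ there is a $G_e$-equivariant bijection between the unions of the axes of $G_e$ in $\Omega_v$ and in $\Omega_w$, which matches $M_v$ with $M_w$ up to a finite set.
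Then $G$ acts freely on a CAT(0) cube complex.
\end{prop}

\begin{proof}
Translate the data over the Bass--Serre tree $T$.
Each vertex $v$ of $T$ now has a set $\Omega_v$ and a commensurability class of subsets, which we call \emph{admissible}.
For each edge $e$ at $v$, let $S_{e,v}\subset\Omega_v$ be the union of the axes of $G_e$.
By Lemma~\ref{lem:axes} we can choose, equivariantly, sets $N_{e,v}\subset\Omega_v-S_{e,v}$ commensurate with $M-S_{e,v}$ for admissible $M$.

Form a $G$-set $\Omega$ from $\bigsqcup_v\Omega_v$ by identifying $S_{e,v}$ with $S_{e,w}$ for every edge $e=vw$.
Since $T$ is a tree, each $\Omega_v$ embeds in $\Omega$, and $\Omega_v\cap\Omega_w=S_{e,v}$ for $e=vw$. For $\omega\in\Omega$, the vertices $v$ with $\omega\in\Omega_v$ span a subtree $T_\omega$.

An admissible set $M\subset\Omega_v$ extends to a set $\widehat M\subset\Omega$ as follows.
Given $\omega\notin\Omega_v$, let $w$ be the vertex of $T_\omega$ nearest to $v$, and let $e$ be the edge at $w$ leading towards $v$. Put $\omega$ in $\widehat M$ if and only if $\omega\in N_{e,w}$. This rule is $G$-equivariant.

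Let $e=vw$ be an edge, and let $M\subset\Omega_v$ and $M'\subset\Omega_w$ be admissible.
Then $\widehat M$ and $\widehat M'$ agree outside $\Omega_v\cup\Omega_w$.
They are commensurate on $\Omega_v\cap\Omega_w$ by hypothesis.
On $\Omega_v-\Omega_w$ they restrict to $M-S_{e,v}$ and $N_{e,v}$, which are commensurate, and similarly on $\Omega_w-\Omega_v$.
Hence all the sets $\widehat M$ are commensurate, and we have a commensurating action of $G$.
For $g\in G_v$ we have $\widehat M\mathbin{\triangle} g\widehat M=M\mathbin{\triangle} gM$, so every nontrivial elliptic element has positive length.
Thus $G$ acts freely on the product of $T$ with the cube complex of this action.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}(\ref{B1})]
Suppose $G$ acts freely, and let $\Xi_v$ consist of the homomorphisms $\xi_O$ for the axes of $G_v$. They span because $\ell$ is positive on nontrivial elements. The norms are equitable because $\ell$ is invariant under conjugation.

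Conversely, take equitable norms and clear denominators, so that each $\xi\in\Xi_v$ is integer valued.
Let $G_v$ act by translations on the cubulated space $\R^{\Xi_v}$, and consider the action on halfspaces.
Suppose that $\xi$ restricts on an edge group $G_e$ to $k\eta$, where $k>0$ and $\eta:G_e\to\Z$ is onto.
The corresponding factor $\R$ contributes $2k$ axes of $G_e$. Each is a copy of $\Z$ on which $G_e$ acts through $\eta$. The set $M$ contains the positive end of $k$ of them and the negative end of the other $k$.
The functions $|\eta|$ for distinct pairs $\pm\eta$ are linearly independent, since they fail to be differentiable along distinct hyperplanes.
So the restriction of $\|\cdot\|_v$ to $G_e$ determines the number of axes of each kind, and Proposition~\ref{prop:glue} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB}(\ref{B2})]
Let $P_v$ consist of a basis of $G_v$ and generators of the nontrivial incident edge groups.
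The hyperplanes $\{\xi:\xi(p)=0\}$, for $p\in P_v$, cut $\Hom(G_v,\Q)$ into finitely many pointed cones. On each cone every function $\xi\mapsto|\xi(p)|$ is linear.
Each $\xi\in\Xi_v$ is a sum of vectors on the extreme rays of a cone containing it. Replacing $\xi$ by these summands changes no $\|p\|_v$ and preserves the spanning condition.
So it suffices to use positive multiples of finitely many computable vectors.
For each choice of spanning subsets of these vectors, we must test whether a system of rational linear equations has a positive solution. This is decidable.
\end{proof}

\section{Diagonal Walls Require Finite Quotients}\label{sec:negative}

Throughout Sections \ref{sec:negative}--\ref{sec:cocompact}, $Y$ is a compact connected nonpositively curved square complex with $B=\pi_1Y\neq1$.
Let $b_1,\dots,b_r$ be nontrivial elements generating $B$, and let $Y',B',b_i'$ be second copies.
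Let $X=Y\vee Y'\vee S^1$, and define
\begin{gather*}
\Gamma=\pi_1X=B*B'*\la w\ra,\qquad g=b_1b_1'\cdots b_rb_r',\qquad x=wgw^{-1}g^{-1},\\
A=\Gamma\times\la u\ra,\qquad V=\la x,u\ra\cong\Z^2,\\
G_2=\la A,s\mid s^{-1}x^2s=xu\ra,\qquad G_1=\la G_2,t\mid t^{-1}u^2t=x^3u\ra .
\end{gather*}

\begin{lem}\label{lem:cat0}
$G_1$ and $G_2$ are fundamental groups of compact nonpositively curved $3$-dimensional spaces, and $G_2$ acts freely on a CAT(0) cube complex.
\end{lem}

\begin{proof}
Represent $x$ by a closed geodesic of length $L$ in $X$, and $u$ by a circle of length $\sqrt3L$. Their product is a flat torus mapping by a local isometry to $X\times S^1$.
As in Example~\ref{exmp}, the two ends of each tube are closed geodesics of equal length. Attaching such tubes preserves nonpositive curvature \cite[II.11.13]{BH}.

For the action of a cyclic group $\la c\ra$ on halfspaces, there are $\ell(c)$ axes, each a copy of $\Z$. Taking complements shows that $M$ contains the forward end of exactly half of them.
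Let $A$ act freely on $\wt X\times\R$, with $u$ translating the cubulated line by $\ell(x)/2$.
Then $\ell(u)=\ell(x)$, so $\ell(xu)=\ell(x)+\ell(u)=\ell(x^2)$. Now apply Proposition~\ref{prop:glue}.
\end{proof}

The centralizer of an element permutes its finitely many axes. The next lemma draws a quantitative conclusion from this familiar fact.

\begin{lem}\label{lem:central}
Let $2\le d\le\infty$, and let $N$ be a group with no proper subgroup of finite index at most $d$.
If $N\times\la u\ra$ acts on a CAT(0) cube complex of dimension at most $d$, then $N$ has finite orbits on $W(u)$.
\end{lem}

\begin{proof}
The group $N$ permutes the axes $O_1,\dots,O_k$ of $\la u\ra$. Let $N_0$ be the finite index normal subgroup preserving each of them.
An element $n\in N_0$ acts on $O_i$ as $u^{c_i(n)}$, where $c_i:N_0\to\Z$ is a homomorphism.

Suppose $c_i(n)\neq c_j(n)$. Then $nu^{-c_j(n)}$ fixes $O_j$ pointwise and translates $O_i$, while $nu^{-c_i(n)}$ does the opposite. By Lemma~\ref{lem:cross}, each halfspace in $O_i$ crosses each halfspace in $O_j$.
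So the finite set $\{c_1,\dots,c_k\}$ has at most $d$ distinct members.
The group $N$ permutes this set by conjugation, and by hypothesis it does so trivially.

Since $c_i$ is $N$-invariant, composing it with the transfer $N\to N_0/[N_0,N_0]$ gives a homomorphism $N\to\Z$ that restricts to $[N:N_0]\,c_i$ on $N_0$.
This homomorphism vanishes, as $N$ has no subgroup of index two. Hence $N_0$ acts trivially on $W(u)$.
\end{proof}

\begin{prop}\label{prop:negative}
\begin{enumerate}
\item\label{N1} If $B$ has no proper finite index subgroup, then $u$ fixes a point in every action of $G_1$ on a CAT(0) cube complex.
\item\label{N2} If $G_2$ acts freely on a CAT(0) cube complex of dimension at most $d$, where $2\le d<\infty$, then $B$ has a proper subgroup of index at most $d$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $d=\infty$ in case (\ref{N1}). In both cases, suppose that $B$ has no proper subgroup of finite index at most $d$.
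The subgroup $N\le\Gamma$ generated by $B$, $B'$, $wBw^{-1}$ and $wB'w^{-1}$ has the same property, and it contains $x$.
By Lemma~\ref{lem:central}, $x$ has finite orbits on $W(u)$. By \eqref{eq:W} this means that
\begin{equation}\label{eq:nodiag}
\xi_O(x)\,\xi_O(u)=0\quad\text{for every axis $O$ of $V$.}
\end{equation}

(\ref{N1}) By Lemma~\ref{lem:axes}, $\ell(x^pu^q)=|p|\ell(x)+|q|\ell(u)$. The two tubes give $\ell(u)=\ell(x)$ and $\ell(u)=3\ell(x)$, so $\ell(u)=0$.

(\ref{N2}) Let $\delta(c)\le d$ be the largest number of pairwise crossing halfspaces in $W(c)$.
By \eqref{eq:W} and \eqref{eq:nodiag}, $W(xu)=W(x)\sqcup W(u)$.
Each $\hh\in W(x)$ is fixed by a nontrivial power of $u$, and each $\kk\in W(u)$ by a nontrivial power of $x$. So $\hh$ and $\kk$ cross, by Lemma~\ref{lem:cross}.
As the action is free, $W(u)\neq\emptyset$, and therefore $\delta(xu)\ge\delta(x)+1$.
But $xu$ is conjugate to $x^2$, so $\delta(xu)=\delta(x^2)=\delta(x)$. This is a contradiction.
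\end{proof}

\section{Finite Quotients Give Finite Dimensional Cubulations}

\begin{lem}\label{lem:order}
If $B$ has a proper finite index subgroup, then $B*B'$ has a finite quotient $Q$ in which the order of $g$ is divisible by $6$.
\end{lem}

\begin{proof}
Let $Q_0$ be a nontrivial finite quotient of $B$. After deleting the pairs $b_ib_i'$ that become trivial, the image of $g$ in $Q_0*Q_0$ is a nonempty alternating word of even length. So it has infinite order.
Some nontrivial power $g^j$ lies in a free normal subgroup $F$ of finite index in $Q_0*Q_0$.
For $p=2,3$ there is a characteristic subgroup $F_p\le F$ of $p$-power index that does not contain $g^j$. Take $Q=(Q_0*Q_0)/(F_2\cap F_3)$.
\end{proof}

\begin{lem}\label{lem:hull}
The group $\la x\ra$ acts cocompactly on a convex subcomplex of $\wt X$. The group $\la g\ra$ acts cocompactly on a convex subcomplex of the universal cover of $Y\vee Y'$.
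\end{lem}

\begin{proof}
Each of these complexes is a tree of pieces joined at cut vertices, where a piece is a copy of $\wt Y$ or a single edge.
The words defining $x$ and $g$ are cyclically reduced. So each determines an invariant bi-infinite sequence of cut vertices, whose consecutive pairs lie in distinct pieces.
The cubical convex hull of each pair is finite. Take the union of these hulls.
\end{proof}

The next proof realizes the twelve homomorphisms of Example~\ref{exmp} inside a wreath product.
Combining such a homomorphism with the Bass--Serre tree is an idea used for abelian vertex groups in \cite{MM}. The use of walls parallel to the tubes to obtain local finiteness comes from \cite{W2}.

\begin{prop}\label{prop:positive}
If $B$ has a proper finite index subgroup, then $G_1$, and hence its subgroup $G_2$, acts freely on a locally finite, finite dimensional CAT(0) cube complex.
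\end{prop}

\begin{proof}
\underline{\textbf{Stage 1:}} \emph{A square root of $x$.}
Let $P=(\Gamma\times\Gamma)\rtimes\la\sigma\ra$ act on $D=\wt X\times\wt X$, where $\sigma$ exchanges the factors. Embed $\Gamma$ diagonally in $P$.
The element $y=(x,1)\sigma$ satisfies $y^2=x$, so $\la y\ra$ acts freely on $D$.
Let $C\subset\wt X$ be the convex subcomplex from Lemma~\ref{lem:hull}. Then $y$ preserves $C\times C$. Fix a vertex $o\in C\times C$.

\underline{\textbf{Stage 2:}} \emph{Diagonal walls.}
Take $Q$ from Lemma~\ref{lem:order} and write $|Q|=2m$.
As $g$ has even order in $Q$, there is a function $\eta:Q\to\{0,1\}$ with $\eta(gq)=1-\eta(q)$ for all $q$.
Define $\theta:\Gamma\to\Z^Q\rtimes Q$ by mapping $B*B'$ onto $Q$ and sending $w$ to $\eta$.
Then $\theta(x)=\eta-g\eta$ lies in $\Z^Q$, and has $m$ entries equal to $1$ and $m$ entries equal to $-1$.

Identify $\Z$ with $\la y\ra\le P$. For $k\in\{\pm1,\pm3\}$, extend $\theta$ to a homomorphism
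\[
\theta_k:A\to P^Q\rtimes\Sym(Q)
\]
by sending $u$ to the constant function $y^k$, which commutes with the image of $\theta$.
We also use four homomorphisms $A\to P$:
\begin{itemize}
\item the projection $\pi:A\to\Gamma\le P$;
\item the composite of $\pi$ with an automorphism of $\Gamma$ that inverts $x$;
\item the two homomorphisms that kill $\Gamma$ and send $u$ to $y^{2}$ and to $y^{-2}$.
\end{itemize}
The required automorphism exists. Indeed, fixing $B*B'$ and inverting $w$ sends $x$ to $w^{-1}x^{-1}w$, and we then conjugate by $w$.

Take the product of the four maps $\theta_k$ with $m$ copies of each of these four homomorphisms. This gives
\[
\Phi:A\to P^I\rtimes\Sym(I),\qquad |I|=12m .
\]
For $v\in V$ we have $\Phi(v)=(y^{\xi_i(v)})_{i\in I}$, where each member of the set $\Xi$ of Example~\ref{exmp} occurs exactly $m$ times among the $\xi_i$.
By property (a), there are permutations $\Phi(s),\Phi(t)\in\Sym(I)$ that extend $\Phi$ to a homomorphism on $G_1$.

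Thus $G_1$ acts on $D^I$, which is a locally finite, finite dimensional CAT(0) cube complex. The subgroup $A$ acts freely.
Indeed, an element with nontrivial $\Gamma$-component fixes no point in a coordinate given by $\pi$. A nontrivial power of $u$ fixes no point in a coordinate where $u$ acts as $y^2$.

\underline{\textbf{Stage 3:}} \emph{The cube complex.}
For $c\in\{x^2,xu,u^2,x^3u\}$, let $K_c\subset D^I$ be the product whose $i$th factor is $C\times C$ if $\xi_i(c)\neq0$, and is $\{o\}$ if $\xi_i(c)=0$.
It is convex and invariant under $c$. Moreover $sK_{xu}=K_{x^2}$ and $tK_{x^3u}=K_{u^2}$.

Let $T$ be the Bass--Serre tree of $G_1$ as a double HNN extension of $A$. Let $e_s$ and $e_t$ be the edges joining the vertex $A$ to $sA$ and to $tA$. Their stabilizers are $\la x^2\ra$ and $\la u^2\ra$. Define
\[
\mathcal X=(D^I\times T^{0})\ \cup\ G_1(K_{x^2}\times e_s)\ \cup\ G_1(K_{u^2}\times e_t)\ \subset\ D^I\times T .
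\]
This is a tree of CAT(0) cube complexes with convex edge spaces, so it is a finite dimensional CAT(0) cube complex.
The action of $G_1$ is free, because an element fixing a point is conjugate into $A$.

\underline{\textbf{Stage 4:}} \emph{Local finiteness.}
The edge spaces attached to the vertex space over $A$ are the sets $aK_c$, one for each of the four elements $c$ and each coset $a\la c\ra$ in $A$.
Fix $c$ and a vertex $p$ of $D^I$. We must show that the elements $a\in A$ with $a^{-1}p\in K_c$ lie in finitely many cosets $a\la c\ra$.

Consider a coordinate given by $\pi$. Since $\Gamma$ acts freely on $\wt X$ and $\la x\ra$ acts cocompactly on $C$, we have $a^{-1}=vf$, where $v\in V$ and $f$ lies in a fixed finite subset of $A$.
Now fix $f$. By property (b) there is a coordinate $i$ with $\xi_i(c)=0$.
The equation $y^{\xi_i(v)}(fp)_i=o$ determines $\xi_i(v)$.
So $v$ lies in a single coset of $\ker\xi_i$, which is a cyclic group containing $\la c\ra$ with finite index. This proves local finiteness.
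\end{proof}

\section{Finite Quotients and Cocompact Cubulations}\label{sec:cocompact}

Let $E=\Z^2\rtimes\la g\ra$, where the generator $g$ of the infinite cyclic factor acts by a matrix $\rho$ of order six. Let
\[
G_3=(B*B')*_{\la g\ra}E .
\]
The group $E$ is the fundamental group of a closed flat $3$-manifold. Scale this manifold so that the closed geodesics representing $g$ in it and in $Y\vee Y'$ have the same length, and join them by a tube.
This shows that $G_3$ is a CAT(0) group.

We use two known results.
A virtually abelian subgroup is \emph{highest} if none of its finite index subgroups lies in a virtually abelian subgroup of larger rank.
Wise and Woodhouse proved that if a group acts properly and cocompactly on a CAT(0) cube complex, then each highest virtually abelian subgroup acts cocompactly on a convex subcomplex \cite{WW}.
Hagen proved that if an $n$-dimensional crystallographic group acts properly and cocompactly on a CAT(0) cube complex, then its point group is conjugate in $\mathrm{GL}_n(\R)$ to a group of signed permutation matrices \cite{Hagen}.

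\begin{prop}\label{prop:cocompact}
Some finite index subgroup of $G_3$ acts properly and cocompactly on a CAT(0) cube complex if and only if $B$ has a proper finite index subgroup.
\end{prop}

\begin{proof}
Suppose $B$ has no proper finite index subgroup.
Every finite quotient of $G_3$ kills $B*B'$, and hence $g$. It then kills $\Z^2$, since $\det(1-\rho)=1$.
So we need only show that $G_3$ itself has no such action.

A nontrivial element of $\Z^2$ is not conjugate in $E$ into $\la g\ra$. So it fixes exactly one vertex of the Bass--Serre tree, and its centralizer lies in $E$.
If a virtually abelian group contains a finite index subgroup of $E$, then one of its finite index subgroups centralizes such an element, so its rank is three. Thus $E$ is highest.
The point group of $E$ contains a rotation of trace $2$, and no signed permutation matrix of size three has trace $2$. The two quoted results show that $G_3$ has no proper cocompact action.

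Conversely, take $Q$ from Lemma~\ref{lem:order}, and let $k$ be the order of $g$ in $Q$.
Let $K$ be the kernel of the map $G_3\to B*B'\to Q$ that kills $\Z^2$.
Since $6$ divides $k$, we have $K\cap E=\Z^2\times\la g^k\ra$.
So $K$ splits as a star of groups. The centre is the fundamental group of the finite cover $\widehat Y$ of $Y\vee Y'$ determined by $Q$. Each leaf is a copy of $\Z^2\times\la g^k\ra$, attached along a conjugate of $\la g^k\ra$.

Let $C$ be the convex subcomplex for $g$ from Lemma~\ref{lem:hull}.
Realize each edge group by $C/\la g^k\ra$, and each leaf by the product of $C/\la g^k\ra$ with a square torus.
All attaching maps are local isometries. So the resulting graph of spaces is a compact nonpositively curved cube complex with fundamental group $K$.
\end{proof}

\begin{thm}\label{thm:summary}
Presentations of the CAT(0) groups $G_1,G_2,G_3$ can be computed from $Y$, and $G_2$ acts freely on a CAT(0) cube complex. The following are equivalent:
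\begin{enumerate}
\item\label{S1} $B$ has a proper finite index subgroup.
\item\label{S2} $G_1$ acts freely on a CAT(0) cube complex.
\item\label{S3} $G_1$ acts freely on a locally finite, finite dimensional CAT(0) cube complex.
\item\label{S4} $G_2$ acts freely on a finite dimensional CAT(0) cube complex.
\item\label{S5} A finite index subgroup of $G_3$ acts properly and cocompactly on a CAT(0) cube complex.
\end{enumerate}
\end{thm}

\begin{proof}
The word problem is uniformly solvable for compact nonpositively curved square complexes, so the generators $b_i$, and then the presentations, can be computed. The statement about $G_2$ is in Lemma~\ref{lem:cat0}.

(\ref{S1}) $\Rightarrow$ (\ref{S3}) is Proposition~\ref{prop:positive}, and (\ref{S3}) implies both (\ref{S2}) and (\ref{S4}).

(\ref{S2}) $\Rightarrow$ (\ref{S1}) and (\ref{S4}) $\Rightarrow$ (\ref{S1}) are Proposition~\ref{prop:negative}.

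(\ref{S1}) $\Leftrightarrow$ (\ref{S5}) is Proposition~\ref{prop:cocompact}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainA} and Corollary~\ref{cor:dim}]
It is decidable whether $B$ is trivial. So by Theorem~\ref{thm:summary}, an algorithm for any of the three problems would contradict Theorem~\ref{thm:BW}.

Suppose the least dimension had a computable bound, and let $d\ge2$ be such a bound computed from the presentation of $G_2$.
By Propositions~\ref{prop:positive} and~\ref{prop:negative}(\ref{N2}), if $B$ has a proper finite index subgroup then it has one of index at most $d$.
The latter can be tested, again contradicting Theorem~\ref{thm:BW}.
\end{proof}

\section{Equitable Norms are Undecidable in Rank Two}\label{sec:compute}

In this section we prove Theorem~\ref{mainB}(\ref{B3}).
A \emph{measure} means a finitely supported measure on $\Q$ with nonnegative rational weights. We write $\delta_n$ for the unit mass at $n$.

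\begin{defn}
An \emph{affine system} in unknown measures $\mu_1,\dots,\mu_k$ is a finite list of equations
\begin{equation}\label{eq:affine}
\sum_{i\in L}(f_i)_*\mu_i=\sum_{i\in L'}(f_i')_*\mu_i .
\end{equation}
Here $L$ and $L'$ are nonempty subsets of $\{1,\dots,k\}$, and the $f_i$ and $f_i'$ are rational affine maps of $\Q$, possibly constant. These sets and maps may vary from one equation to the next.
\end{defn}

In the next construction, each equation becomes an edge group of rank two. Tubes keep the unknowns apart by forcing equality in the triangle inequality, as they do in Gersten's group \cite{Gersten}.

\begin{prop}\label{prop:encode}
From an affine system one can compute a one-vertex graph of free abelian groups, with edge groups of rank at most two, that has equitable norms if and only if the system has a solution with every $\mu_i\neq0$.
\end{prop}

\begin{proof}
The vertex group is a direct sum of \emph{blocks}. There is one block for each unknown, and one \emph{auxiliary} block for each side of each equation.
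Block $i$ is a copy of $\Z^3$ with basis $h_i,m_i,z_i$. A second basis is
\[
P_i=\{z_i,\ z_i+h_i,\ z_i+m_i\}.
\]
For all $p\in P_i$ and $q\in P_j$ with $i\neq j$, add three cyclic edge groups, which identify
\begin{equation}\label{eq:tubes}
p\ \text{ with }\ q,\qquad p+q\ \text{ with }\ 2p,\qquad p-q\ \text{ with }\ 2p .
\end{equation}
Consider the left side of \eqref{eq:affine}. Write $f_i(n)=\alpha_in+\beta_i$, and let $\kappa$ be the auxiliary block of this side. Define an injective linear map on $\Q^2$ by
\[
\iota(a,b)=a\sum_{i\in L}h_i+b\Big(m_\kappa+\sum_{i\in L}(\alpha_im_i+\beta_ih_i)\Big).
\]
Define $\iota'$ from the right side in the same way. Add an edge group $\Z^2$ attached by $r\iota$ and $r\iota'$, where the integer $r>0$ clears all denominators.

Suppose that $\Xi$ is a family of homomorphisms, each vanishing on all blocks but one. For the block $i$ of an unknown, define
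\[
\mu_i=\sum_{\xi\in\Xi,\ \xi(h_i)\neq0}|\xi(h_i)|\;\delta_{\xi(m_i)/\xi(h_i)} .
\]
If $i\in L$ and $\xi(h_i)\neq0$, then $\xi(\iota(a,b))=\xi(h_i)\big(a+bf_i(n)\big)$, where $n=\xi(m_i)/\xi(h_i)$. For every other $\xi\in\Xi$, the value $\xi(\iota(a,b))$ is a constant multiple of $b$. Therefore
\begin{equation}\label{eq:norm}
\|\iota(a,b)\|=c\,|b|+\int|a+bn|\,d\nu(n),\qquad \nu=\sum_{i\in L}(f_i)_*\mu_i,
\end{equation}
for some $c\ge0$. There is a similar formula for $\iota'$, with a constant $c'$.
The function $|b|$ and the functions $|a+bn|$, for $n\in\Q$, are linearly independent.
So the norms agree across this edge if and only if \eqref{eq:affine} holds and $c=c'$.

Now suppose $\Xi$ gives an equitable norm. By \eqref{eq:tubes} we have $\|p+q\|=\|p-q\|=\|p\|+\|q\|$.
So every $\xi\in\Xi$ satisfies both $\xi(p)\xi(q)\ge0$ and $\xi(p)\xi(q)\le0$, and hence vanishes on all blocks but one.
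The measures $\mu_i$ then solve the system. They are nonzero because $\Xi$ spans.

Conversely, suppose we are given a solution with every $\mu_i\neq0$.
We first choose homomorphisms $\eta$ supported on single blocks and vanishing on every $z_i$. We record them by their values on $(h_i,m_i)$.
For the block of $\mu_i$, take $(\gamma,\gamma n)$ for each atom $\gamma\delta_n$ of $\mu_i$, together with $(0,1)$.
For an auxiliary block $\kappa$, take $(1,0)$ and $(0,\gamma_\kappa)$ with $\gamma_\kappa>0$.
The number $\gamma_\kappa$ is added to the constant in \eqref{eq:norm} for its own side, and affects no other edge group. So we can arrange that $c=c'$ for every equation.

It remains to satisfy \eqref{eq:tubes}. Let $k_i$ be the number of homomorphisms chosen on block $i$, and let $z_i^*$ be the coordinate function of $z_i$.
For a large integer $R$, replace each $\eta$ on block $i$ by the pair
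\[
\tfrac12\eta+\tfrac{R}{k_i}z_i^*,\qquad \tfrac12\eta-\tfrac{R}{k_i}z_i^* .
\]
The new family spans, and the norm is unchanged on the span of all the $h_i$ and $m_i$.
When $R$ is large, each pair contributes $2R/k_i$ to the norm of each $p\in P_i$. So $\|p\|=2R$ for all $i$ and all $p\in P_i$.
The norm is additive over the blocks, so $\|p\pm q\|=4R=\|2p\|$ in \eqref{eq:tubes}. Thus the norm is equitable.
\end{proof}

We apply this to the following theorem, which is a form of the halting problem for counter machines.

\begin{thm}[Conway \cite{Conway}]\label{thm:conway}
Consider maps $\phi$ from the positive integers to themselves, specified by a modulus $p$ and rationals $a_1,\dots,a_p$, with $\phi(n)=a_in$ when $n\equiv i\pmod p$.
No algorithm decides, given $\phi$ and a positive integer $n_0$, whether the forward orbit of $n_0$ contains $1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{mainB}(\ref{B3})]
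Given $\phi$ and $n_0$, consider the following affine system in unknowns $\mu_1,\dots,\mu_p$, $\nu_1,\dots,\nu_p$ and $\lambda$:
\begin{align}
\mu_i+\nu_i&=(n\mapsto i)_*\mu_i+(n\mapsto n+p)_*\nu_i\qquad(1\le i\le p),\label{eq:support}\\
\sum_i\mu_i+(n\mapsto1)_*\lambda&=\sum_i(n\mapsto a_in)_*\mu_i+(n\mapsto n_0)_*\lambda.\label{eq:flow}
\end{align}

Equation \eqref{eq:support} can be solved for $\nu_i$ if and only if $\mu_i$ is supported on $\{i,i+p,i+2p,\dots\}$.
Indeed, for $\mu_i=\delta_{i+kp}$ we take $\nu_i=\delta_i+\delta_{i+p}+\dots+\delta_{i+(k-1)p}$, and we extend by linearity.
Conversely, if $n\neq i$ lies in the support of $\mu_i+\nu_i$, then so does $n-p$. The support is finite, so repeated subtraction must reach $i$.

Thus a solution amounts to a measure $\mu=\sum_i\mu_i$ on the positive integers with
\[
\mu+\gamma\delta_1=\phi_*\mu+\gamma\delta_{n_0},
\]
where $\gamma$ is the total mass of $\lambda$.
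If $\phi^k(n_0)=1$, then $\mu=\sum_{0\le j<k}\delta_{\phi^j(n_0)}$ is a solution with $\gamma=1$.
Suppose instead that the forward orbit $O$ of $n_0$, including $n_0$ itself, does not contain $1$. Then
\[
\mu(O)=\mu(\phi^{-1}O)+\gamma\ge\mu(O)+\gamma,
\]
so $\gamma=0$. Hence there is a solution with $\lambda\neq0$ if and only if the orbit of $n_0$ contains $1$.

Suppose that the existence of equitable norms were decidable.
For each set of unknowns containing $\lambda$, set the other unknowns to zero and delete any equation whose sides both become empty.
If just one side of some equation becomes empty, then there is no solution in which the remaining unknowns are all nonzero. Otherwise we have an affine system, and Proposition~\ref{prop:encode} decides whether there is such a solution.
These finitely many tests decide whether there is a solution with $\lambda\neq0$, contradicting Theorem~\ref{thm:conway}.
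By Theorem~\ref{mainB}(\ref{B1}), the existence of a free action on a CAT(0) cube complex is undecidable for these groups.
\end{proof}

\end{document}
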